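\documentclass[english,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Norm}{\operatorname{N}}

\title[$R$-equivalence over varying $p$-adic fields]{Unbounded $R$-equivalence on rationally connected varieties, over all large $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A smooth projective rationally connected variety over a $p$-adic field has finitely many $R$-equivalence classes. It has at most one if it has good, separably rationally connected reduction and the residue field is large. We show that for bad reduction, no finite extension of the base field need restore triviality, or even boundedness. For each odd $p$ we give a unirational threefold with more than $\frac12(\sqrt q-1)^2$ classes over \emph{every} finite extension of $\QQ_p$ with residue field $\FF_q$, and we give a similar fourfold for $p=2$. We also prove that the number of classes on any fixed variety is at most exponential in the degree of the field. The key ingredient is an unramified Brauer class which vanishes outside a tube around an elliptic curve.
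\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Most of what is known about $R$-equivalence on a smooth projective rationally connected variety $X$ over a $p$-adic field $K$ concerns either one field at a time, or varieties with good reduction. Koll\'ar \cite{K99} proved that $X(K)/R$ is finite. If $X$ has smooth, separably rationally connected reduction, then $X(K)/R$ is determined by the special fibre \cite{K04}, and it has at most one element once the residue field is large enough, by Koll\'ar and Szab\'o \cite{KS}. See \cite{CT} and \cite{Wit} for surveys.

One may hope that the hypothesis on the reduction can be traded for a finite extension of the base field.

\medskip
\noindent\textbf{Question.} \emph{Is there a finite extension $K'$ of $K$ such that $X(L)/R$ is a single point for all finite extensions $L$ of $K'$, or at least has bounded cardinality?}
\medskip

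The answer is yes in the good reduction case above. It is also yes for geometrically rational varieties, and hence in dimension at most two. We have not found the question stated in print. The nearest negative evidence that we know comes from Brauer classes on quotients by $p$-groups, which can have non-constant evaluation at places above $p$, see \cite{DLN}. Such classes cannot disprove boundedness by evaluation alone, since the order of $\Br (X_L)/\Br (L)$ is bounded independently of $L$.

\subsection{}
In this paper we answer both parts of the question negatively, for every prime $p$. For odd $p$, the example has the smallest possible dimension. Put
$$
F_t=w^2-u^3-tu^2-u,
$$
and let $X$ be a smooth projective model of the threefold
\begin{equation}\label{eq:intro}
(y_0^2-uy_1^2)\,F_{p^3}\,F_{p+p^3}=F_0\,F_p
\end{equation}
in the variables $u,w,y_0,y_1$. It is unirational over $\QQ$. Let $E$ be the elliptic curve $w^2=u^3+u$. We show that
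$$
\#\,X(L)/R\ \geq\ 1+\tfrac12\,\#E(\FF_q)
$$
for every finite extension $L$ of $\QQ_p$ with residue field $\FF_q$, whatever its ramification. Moreover, $\frac12\#E(\FF_q)$ of these classes lie in a single rational equivalence class, so they cannot be told apart by any invariant of zero-cycles. See Theorem \ref{main} and Corollary \ref{cor:padic}. Consequences for number fields and for two-dimensional local fields are given in Section \ref{sec:conseq}.

\subsection{}
The idea of forcing rational curves to specialize into a curve of positive genus goes back to Koll\'ar's examples with infinitely many $R$-equivalence classes over real fields such as $\QQ(t)$, see \cite{K04}. There it is an anisotropic form with constant coefficients which does the forcing. Such a form becomes isotropic over a finite extension, so this mechanism cannot answer the question above.

Here the anisotropy is supplied by the point itself. We construct a class $\alpha\in\Br(X)$ which vanishes outside a tube around $E$. If $\alpha$ is non-zero at an $L$-point, then it is a non-zero constant along every rational curve through that point. This constant stays non-zero at all Gauss points of the curve. Hence these Gauss points all map into the tube, and the reduction in $E$ cannot move. The class $\alpha$ is of the type introduced by Artin and Mumford \cite{AM}, and we check that it is unramified by the valuative method of Colliot-Th\'el\`ene and Ojanguren \cite{CTO}.

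\subsection{}
In the opposite direction, we make Koll\'ar's finiteness theorem uniform in the field. For any $X$ there is an integer $N$ such that, over every $L$, points which are congruent modulo $N\cM_L$ are $R$-equivalent; here $\cM_L$ is the maximal ideal of the valuation ring. See Theorem \ref{upper}. Measuring precision by the ideals $N\cM_L$, in order to allow arbitrary ramification, follows \cite{CH}. Thus $\#X(L)/R$ is at most exponential in $[L:\QQ_p]$. By the example, this order of growth is attained in unramified towers over every base field.

Note that our lower bound depends only on the residue field. We do not determine whether $\#X(L)/R$ can be unbounded when the residue field is fixed and the ramification index grows.

\section{Valued fields, $R$-equivalence and Brauer classes}

We fix notation and recall the standard facts that we use.

\subsection{Valued fields}
By a complete field we mean a field $H$ which is complete for a non-trivial non-archimedean absolute value $|\cdot|$. We write $\cO_H$ for its valuation ring, $\cM_H$ for the maximal ideal, and $a\equiv b$ for $|a-b|<1$. If $\ell$ is invertible in $\cO_H$, then every $b\equiv 1$ is an $\ell$-th power, by Hensel's lemma. By a $p$-adic field we mean a finite extension of $\QQ_p$.

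\subsection{$R$-equivalence}
Let $X$ be a projective variety over a field $L$. Two points of $X(L)$ are directly $R$-equivalent if they are $\varphi(0)$ and $\varphi(\infty)$ for an $L$-morphism $\varphi:\PP^1\to X$. This relation generates $R$-equivalence, and $R$-equivalent points are rationally equivalent as zero-cycles. In characteristic zero, $X(L)/R$ is a birational invariant of smooth projective varieties \cite{CTS}.

\subsection{Brauer classes}\label{sec:brauer}
Let $\ell$ be a prime and let $F$ be a field containing a fixed primitive $\ell$-th root of unity. For $a,b\in F^\times$, write $(a,b)\in\Br(F)$ for the class of the symbol algebra of degree $\ell$. We use the following facts, for which we refer to \cite{CTSk}.

\begin{enumerate}
\item[(B1)] The symbol is bimultiplicative and is killed by $\ell$. It vanishes if $b$ is a norm from $F[\theta]/(\theta^\ell-a)$.
\item[(B2)] Let $\nu$ be a discrete valuation on $F$ for which $\ell$ and $a$ are units. If $b$ is a unit, then $(a,b)$ is unramified at $\nu$. If $b$ is a uniformizer and the residue of $a$ is not an $\ell$-th power, then $(a,b)\neq0$.
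\item[(B3)] Let $X$ be a smooth variety in characteristic zero. Then $\Br(X)$ is the subgroup of the Brauer group of the function field consisting of the classes which are unramified along all prime divisors of $X$.
\item[(B4)] For any field $L$ one has $\Br(\PP^1_L)=\Br(L)$.
\item[(B5)] Let $X$ be a smooth variety over a complete field $H$ and let $\alpha\in\Br(X)$. Then $\xi\mapsto\alpha(\xi)$ is locally constant on $X(H)$. Moreover, $U(H)$ is dense in $X(H)$ for every dense open subvariety $U$.
\end{enumerate}

\section{The varieties $X_{\ell,c}$}\label{sec:var}

From now on, $\ell$ is $2$ or $3$. The case $\ell=3$ is only needed to cover residue characteristic $2$.

\subsection{Two pencils of cubics}\label{sec:pencil}
For a parameter $t$, put
$$
F_t(u,w)=w^\ell-u\,h_t(u,w),\qquad
h_t=\begin{cases}u^2+tu+1&\text{if }\ell=2,\\ u+tw+1&\text{if }\ell=3.\end{cases}
$$
Thus
\begin{equation}\label{eq:pencil}
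F_t=F_0-tM,\qquad\text{where } M=\begin{cases}u^2&\text{if }\ell=2,\\ uw&\text{if }\ell=3.\end{cases}
\end{equation}
Let $E_t$ be the Weierstrass cubic $F_t=0$, with point at infinity $O$, and let $P=(0,0)$. The curve $E:=E_0$ is smooth over every field of characteristic different from $\ell$.

\begin{lem}\label{descent}
Let $F$ be a field of characteristic different from $\ell$, and let $t\in F$ be such that $E_t$ is smooth. There are an isogeny $\psi:E'_t\to E_t$ with kernel $\mu_\ell$ and a homomorphism
$$
\delta:E_t(F)\to F^\times/F^{\times\ell}
$$
with kernel $\psi(E'_t(F))$, such that $\delta(O)=\delta(P)=1$ and $\delta(z)=u(z)$ for all other $z$.
\end{lem}

\begin{proof}
The divisor of $u$ is $\ell(P)-\ell(O)$, and $(P)-(O)$ is not principal. Hence $\theta^\ell=u$ defines a geometrically connected \'etale $\mu_\ell$-torsor $\psi:E'_t\to E_t$. On $E_t$ one has $w^\ell=uh_t$. The function $h_t$ has value $1$ at $P$, and $uh_t/u^{5-\ell}$ has value $1$ at $O$. Since $5-\ell$ is prime to $\ell$, the function $u$ is an $\ell$-th power in the completions at $P$ and at $O$, so the torsor splits above both points. Take a point above $O$ as origin. Then $\psi$ is an isogeny, and its connecting homomorphism $\delta$ sends a point to the class of its fibre.
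\end{proof}

\subsection{The norm equation}\label{sec:defX}
Let $K_0$ be a field of characteristic zero containing a primitive $\ell$-th root of unity $\zeta_\ell$. Let $c\in K_0$ be such that
$$
c_1=0,\qquad c_2=c,\qquad c_3=c^3,\qquad c_4=c+c^3
$$
are pairwise distinct, and put $G_i=F_{c_i}$. Let $B\subset\Aff^2$ be the open set where $uG_1G_2G_3G_4\neq0$. Write $\Norm_u(y)$ for the norm of $y=y_0+y_1\theta+\dots+y_{\ell-1}\theta^{\ell-1}$, where $\theta^\ell=u$. Define $U\subset B\times\Aff^\ell$ by
\begin{equation}\label{eq:U}
\Norm_u(y)=\frac{G_1G_2}{G_3G_4}.
\end{equation}
For $\ell=2$ and $c=p$ this is equation (\ref{eq:intro}).

The variety $U$ is a torsor over $B$ under a torus of dimension $\ell-1$. So it is smooth and geometrically integral, of dimension $\ell+1$. Let $B'\to B$ be the cover obtained by adjoining an $\ell$-th root of $u$, and put $U'=U\times_BB'$. Over $B'$ the norm is a product of $\ell$ independent linear forms. Hence
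\begin{equation}\label{eq:Uprime}
U'\cong B'\times\mathbb G_m^{\ell-1}\quad\text{is an open subvariety of }\Aff^{\ell+1}.
\end{equation}

By Hironaka's theorem, we can choose a smooth projective compactification
$$
X=X_{\ell,c}
$$
of $U$ on which $u$ and $w$ extend to morphisms to $\PP^1$. By (\ref{eq:Uprime}), $X$ is unirational over $K_0$, and in particular rationally connected. Finally, put
\begin{equation}\label{eq:alpha}
\alpha=(u,\ G_1/G_2)\in\Br(U).
\end{equation}

\section{Counting $R$-equivalence classes}

The proof of Theorem \ref{main} uses the three propositions of Section \ref{sec:tech}, which do not depend on the present section.

\subsection{The lower bound}

\begin{thm}\label{main}
Let $X=X_{\ell,c}$ be as in Section \ref{sec:defX}. Let $L\supset K_0$ be a complete discretely valued field with $|c|<1$, whose residue field $k$ has characteristic different from $\ell$. Put
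$$
S=\{z\in E(k)\setminus\{O,P\}\mid u(z)\notin k^{\times\ell}\}.
$$
Then there are points $\xi_*$ and $\xi_z$, for $z\in S$, in $X(L)$ with the following properties.
\begin{enumerate}
\item No two of these points are $R$-equivalent.
\item If $u(z)/u(z')\in k^{\times\ell}$, then $\xi_z$ and $\xi_{z'}$ are rationally equivalent on $X_L$.
\end{enumerate}
\end{thm}

\begin{proof}
We first construct the points. Let $\pi$ be a uniformizer of $L$, and put $t=c\pi$. Since $|c|\leq|\pi|$, one has
$$
\frac{t-c_3}{t-c_1}=1-\frac{c^2}{\pi}\equiv1
\qquad\text{and}\qquad
\frac{t-c_4}{t-c_2}=1-\frac{c^2}{\pi-1}\equiv1 .
$$
So there is $\rho\in L^\times$ with
$$
\rho^\ell=\frac{(t-c_1)(t-c_2)}{(t-c_3)(t-c_4)} .
$$
The curve $E_t$ is smooth over $\cO_L$, with reduction $E$. Let $E_t^\circ$ be the part of the affine curve over $L$ where $M\neq0$. On it one has $G_i=(t-c_i)M$, by (\ref{eq:pencil}). Therefore, taking $y=\rho$ in (\ref{eq:U}) gives a morphism $E_t^\circ\to U_L$. It extends to a morphism
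$$
\iota:E_t\to X_L .
$$

Let $z\in S$. Then $M(z)\neq0$: this is clear for $\ell=2$, and for $\ell=3$ the condition $w(z)=0$ would give $u(z)=-1$, which is a cube. By Hensel's lemma, $z$ lifts to an integral point $\tilde z\in E_t^\circ(L)$. Put $\xi_z=\iota(\tilde z)$. Let $\xi_*$ be the image of any $L$-point of $U'$.

Let us prove (1). By Proposition \ref{unram}, $\alpha$ lies in $\Br(X)$. One has $\alpha(\xi_*)=0$, since $u(\xi_*)$ is an $\ell$-th power. On the other hand,
$$
\alpha(\xi_z)=\Big(u(\tilde z),\ \frac{t}{t-c}\Big)=\Big(u(\tilde z),\ \frac{\pi}{\pi-1}\Big),
$$
which is non-zero by (B2).

Let $Z\subset\Aff^2_k$ be the affine part of $E$. Since $E$ has genus one, every point of $Z$ over a rational function field $k(\sigma)$ is defined over $k$. By Proposition \ref{support}, the hypothesis of Proposition \ref{confine} holds for $\alpha$, the functions $u,w$, and $Z$. Hence every point which is $R$-equivalent to $\xi_z$ has non-zero $\alpha$, and its coordinates $(u,w)$ reduce to $z$. This proves (1).

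Let us prove (2). By Hensel's lemma, $u(\tilde z)/u(\tilde z')$ is an $\ell$-th power in $L$. By Lemma \ref{descent}, $\tilde z-\tilde z'=\psi(Q)$ for some $Q\in E'_t(L)$. Since $E'_t(L)$ is infinite, we can write $Q=Q_1-Q_2$ with $Q_i\in E_t'(L)$ such that both $z_i:=\psi(Q_i)$ lie in $E_t^\circ$. On $E_t$ we then have the linear equivalence
$$
(\tilde z)-(\tilde z')\sim(z_1)-(z_2).
$$
The values $u(z_i)$ are $\ell$-th powers, so $\iota(z_1)$ and $\iota(z_2)$ lift to $U'(L)$. By (\ref{eq:Uprime}), the two lifts lie on a line in $\Aff^{\ell+1}$. Hence $\iota(z_1)$ and $\iota(z_2)$ are $R$-equivalent on $X$. Pushing the linear equivalence forward by $\iota$ gives (2).
\end{proof}

\subsection{Consequences}\label{sec:conseq}

The following answers the question of the introduction.

\begin{cor}\label{cor:padic}
Let $p$ be a prime. Take $\ell=2$ if $p$ is odd and $\ell=3$ if $p=2$, and let $X=X_{\ell,p}$, defined over $\QQ(\zeta_\ell)$. For every finite extension $L$ of $\QQ_p(\zeta_\ell)$, with residue field $\FF_q$, one has
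$$
\#\,X(L)/R\ \geq\ 1+\Big(1-\frac1\ell\Big)\#E(\FF_q)\ \geq\ 1+\tfrac12(\sqrt q-1)^2 .
$$
Moreover, some rational equivalence class in $X(L)$ contains at least $\#E(\FF_q)/\ell$ different $R$-equivalence classes.
\end{cor}

\begin{proof}
Apply Lemma \ref{descent} to $E$ over $\FF_q$. Isogenous elliptic curves have the same number of $\FF_q$-points, and $\mu_\ell(\FF_q)$ has order $\ell$. So $\ker\delta$ has index $\ell$, and $\delta$ takes each of its $\ell$ possible values exactly $\#E(\FF_q)/\ell$ times. The set $S$ is the union of the $\ell-1$ non-trivial fibres of $\delta$. Now use Theorem \ref{main} and Hasse's bound.
\end{proof}

\begin{remark}
The power $X^m$ has at least $(\#X(L)/R)^m$ classes, so the number of classes can grow faster than any prescribed power of $q$. For $p=2$, the Weil restriction of $X$ from $\QQ_2(\zeta_3)$ to $\QQ_2$ has at least $1+\frac12(\sqrt q-1)^2$ classes over every finite extension of $\QQ_2$.
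\end{remark}

\begin{cor}
Let $p$ be odd and let $X=X_{2,p}$, defined over $\QQ$. For every number field $F_0$, the cardinality of $X(F)/R$ is unbounded as $F$ runs over the finite extensions of $F_0$.
\end{cor}

\begin{proof}
Embed $F_0$ in a $p$-adic field $L$ with large residue field. The construction of the points $\xi_z$ only uses a uniformizer and Hensel's lemma. So it can be carried out in the algebraic closure of $\QQ$ inside $L$, which is henselian and dense in $L$. The finitely many $\xi_z$ are then defined over a number field $F$ with $F_0\subset F\subset L$. They are pairwise not $R$-equivalent over $L$, and hence not over $F$.
\end{proof}

Over two-dimensional local fields, even finiteness cannot be restored by a finite extension.

\begin{cor}
Let $p$ be odd, let $c$ be an indeterminate, and let $X=X_{2,c}$. For every finite extension $L$ of $\QQ_p(\!(c)\!)$, the set $X(L)/R$ has the cardinality of the continuum.
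\end{cor}

\begin{proof}
Give $L$ the $c$-adic valuation. Its residue field $k$ is a $p$-adic field, say with residue field $\FF_q$. As in the proof of Corollary \ref{cor:padic}, there is a point of $E(\FF_q)$ at which $u$ is a non-square. Its lifts to $E(k)$ have the cardinality of the continuum, and they all belong to $S$. Apply Theorem \ref{main}.
\end{proof}

\subsection{A uniform upper bound}

Recall that a field $k$ is called large if every smooth $k$-curve with a $k$-point has infinitely many. Fields with a non-trivial henselian valuation are large, and so are pseudo algebraically closed fields \cite{Pop}. We use the following theorem of Koll\'ar, see \cite[Theorem 1.4]{K99}, and \cite{Wit} for the setting of large fields. Let $k$ be a large field of characteristic zero, $X$ a smooth projective rationally connected $k$-variety, and $x\in X(k)$. Then there is a $k$-morphism $f:\PP^1\to X$ with $f(0)=x$ and with $f^*T_X$ ample.

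\begin{thm}\label{upper}
Let $K$ be a number field or a $p$-adic field, and let $X\subset\PP^m_K$ be smooth, projective and rationally connected. There is an integer $N\geq1$ with the following property. For every finite extension $L$ of a non-archimedean completion of $K$, any two points of $X(L)$ with the same image in $\PP^m(\cO_L/N\cM_L)$ are directly $R$-equivalent. In particular, if $L$ has residue characteristic $p$, then
$$
\#\,X(L)/R\ \leq\ (m+1)\,(pN)^{m[L:\QQ_p]}.
$$
\end{thm}

\begin{proof}
The last statement follows from the first, since $\cO_L/N\cM_L$ has at most $(pN)^{[L:\QQ_p]}$ elements.

Suppose that no $N$ works. For each $i\geq 1$, choose a field $L_i$ and points $x_i,y_i\in X(L_i)$ which are congruent modulo $i!\,\cM_{L_i}$ but not directly $R$-equivalent. Let $L^*$ be a non-principal ultraproduct of the $L_i$, with henselian valuation ring $\cO^*$ and maximal ideal $\cM^*$. Let $x,y\in X(L^*)$ be the resulting points.

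Let $\cO'\subset L^*$ be obtained from $\cO^*$ by inverting all positive integers. It is a coarsening of $\cO^*$, hence a henselian valuation ring. It contains $K$, and its maximal ideal is $\cM'=\bigcap_{n\geq1}n\cM^*$. So $x$ and $y$ are $\cO'$-points of $X$ with the same reduction $\bar x$ over $k':=\cO'/\cM'$.

The field $k'$ has characteristic zero, and it is large. Indeed, if $\cO^*/\cM^*$ has positive characteristic, then $\cO^*/\cM'$ is a non-trivial henselian valuation ring of $k'$. Otherwise $k'=\cO^*/\cM^*$ is an infinite ultraproduct of finite fields, and hence is pseudo algebraically closed.

Take $f:\PP^1_{k'}\to X_{k'}$ through $\bar x$ as in Koll\'ar's theorem, and put $g(s)=f(s/(s^2+1))$. Then $g(0)=g(\infty)=\bar x$, and $g^*T_X$ is ample, so that $H^1(\PP^1,g^*T_X(-2))=0$. By \cite[II.1.7 and II.3.5]{Kbook}, the evaluation map
$$
\Hom(\PP^1,X)\to X\times X,\qquad \varphi\mapsto(\varphi(0),\varphi(\infty)),
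$$
is smooth on an affine open neighbourhood $V$ of $g$, which is of finite type over $K$. Since $\cO'$ is henselian, $g$ lifts to an $\cO'$-point of $V$ above $(x,y)$. By \L o\'s's theorem, there is an $i$ such that $V$ has an $L_i$-point above $(x_i,y_i)$. This contradicts the choice of $x_i$ and $y_i$.
\end{proof}

\section{A Brauer class supported in a tube}\label{sec:tech}

In this section we prove the three propositions on which Theorem \ref{main} rests. The first two say that $\alpha$ extends to $X$ and that it vanishes outside a tube around $E$. Both come from one local computation, applied to two different kinds of valuations. The third is a general principle which turns such a class into an invariant of $R$-equivalence.

\subsection{The local computation}

\begin{lem}\label{local}
Let $H$ be a complete field containing $\zeta_\ell$, with $|\ell|=1$. Let $t\in\cO_H$, and let $u,w\in H$ be such that $u\,F_t(u,w)\neq0$. If $|u|\neq1$ or $|w|>1$, then $(u,F_t(u,w))=0$ in $\Br(H)$.
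\end{lem}

\begin{proof}
We show that one of the following holds:
\begin{enumerate}
\item[(a)] $uh_t=u^jb^\ell$ for some $b\in H$ and some $j\geq 1$ prime to $\ell$;
\item[(b)] $|uh_t|<|w|^\ell$.
\end{enumerate}
In case (a), $F_t=w^\ell-u^jb^\ell$ is the norm of $w-b\theta^j$. In case (b), $F_t/w^\ell\equiv1$, so $F_t$ is an $\ell$-th power. Either way the symbol vanishes, by (B1).

Suppose that $\ell=2$. If $|u|<1$ then $h_t\equiv1$, and if $|u|>1$ then $h_t/u^2\equiv1$. Both give (a). If $|u|=1$ and $|w|>1$, then $|uh_t|\leq1<|w|^2$, which is (b).

Suppose that $\ell=3$, and first that $|w|<\max(1,|u|)$. The hypothesis then forces $|u|\neq1$. If $|u|<1$ then $h_t\equiv1$, and if $|u|>1$ then $h_t/u\equiv1$. Both give (a). Finally, suppose that $|w|\geq\max(1,|u|)$. Then $|h_t|\leq|w|$. Since the case $|u|=|w|=1$ is excluded, one also has $|u|<|w|^2$. This gives (b).
\end{proof}

\subsection{Unramifiedness and support}
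We keep the notation of Section \ref{sec:defX}.

\begin{prop}\label{unram}
The class $\alpha$ lies in $\Br(X)$.
\end{prop}

\begin{proof}
Put $\alpha_i=(u,G_i)\in\Br(K_0(X))$, so that $\alpha=\alpha_1-\alpha_2$. By (\ref{eq:U}) and (B1),
\begin{equation}\label{eq:rel}
\alpha_1+\alpha_2=\alpha_3+\alpha_4 .
\end{equation}
Let $H$ be the completion of $K_0(X)$ along a prime divisor of $X$. Note that its absolute value is trivial on $K_0$. By (B3), it suffices to show that all $\alpha_i$ are unramified over $H$.

If $|u|\neq1$ or $|w|>1$, then all $\alpha_i$ vanish over $H$, by Lemma \ref{local}. So assume that $|u|=1$ and $|w|\leq1$. Then all $G_i$ lie in $\cO_H$.

If at most one $G_i$ is a non-unit, then three of the $\alpha_i$ are unramified by (B2), and so is the fourth by (\ref{eq:rel}).

Suppose that $G_i$ and $G_j$ are both non-units, with $i\neq j$. Since $G_i-G_j=(c_j-c_i)M$ and $c_j-c_i\in K_0^\times$, the element $M$ is a non-unit. This is impossible for $\ell=2$. For $\ell=3$ it gives $w\equiv0$, and then $G_i\equiv0$ gives $u\equiv-1$. So $u$ is a cube in $H$, and again all $\alpha_i$ vanish.
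\end{proof}

\begin{prop}\label{support}
Let $H\supset K_0$ be a complete field with $|\ell|=1$ and $|c|<1$. If $\xi\in X(H)$ satisfies $\alpha(\xi)\neq0$, then $(u(\xi),w(\xi))$ lies in
$$
\Omega=\{(u,w)\in H^2\mid |u|=1,\ |w|\leq1,\ |F_0(u,w)|\leq|c|\}.
$$
In particular, this pair is integral, and its residue lies on the affine part of $E$.
\end{prop}

\begin{proof}
The set $\Omega$ is closed in $\PP^1(H)\times\PP^1(H)$. So by (B5) we may suppose that $\xi\in U(H)$, where $\alpha(\xi)$ is given by the symbol (\ref{eq:alpha}). Lemma \ref{local}, applied with $t=c_1$ and with $t=c_2$, shows that $|u|=1$ and $|w|\leq1$. Hence $|M|\leq1$. If $|F_0|>|c|$, then
$$
G_2/G_1=1-cM/F_0\equiv1
$$
is an $\ell$-th power, which contradicts $\alpha(\xi)\neq0$.
\end{proof}

\subsection{Gauss points of rational curves}
Let $L$ be a complete discretely valued field with residue field $k$. For a real number $r>0$, let $H_r$ be the completion of $L(s)$ for the Gauss norm
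$$
\Big|\sum_i a_is^i\Big|_r=\max_i|a_i|\,r^i .
$$
The residue field of $H_r$ is a rational function field $k(\sigma)$ if some positive power of $r$ lies in $|L^\times|$, and it is $k$ otherwise. For each $g\in L(s)$, the function $r\mapsto|g|_r$ is continuous.

The following lemma is standard. We need it for all real $r>0$, including those for which $H_r$ is ramified over $L$, so we include the proof.

\begin{lem}\label{inject}
For every $r>0$, the map $\Br(L)\to\Br(H_r)$ is injective.
\end{lem}

\begin{proof}
Let $D$ be a central division algebra over $L$, with basis $(e_j)$. Since $L$ is complete, its absolute value extends to a multiplicative ultrametric norm on $D$, and there is $C\geq1$ such that
\begin{equation}\label{eq:equiv}
C^{-1}\max_j|a_j|\ \leq\ \Big|\sum_ja_je_j\Big|\ \leq\ C\max_j|a_j|
\end{equation}
for all $a_j\in L$. On $D[s]$, with $s$ central, put $|\sum_i d_is^i|_r=\max_i|d_i|r^i$. This norm is multiplicative, as one sees by considering in each factor the least index at which the maximum is attained. It satisfies (\ref{eq:equiv}) for $a_j\in L[s]$, with $|\cdot|_r$ in place of $|\cdot|$. Hence it extends to a multiplicative norm on $D\otimes_LL(s)$, and then by continuity to $D\otimes_LH_r$, still satisfying (\ref{eq:equiv}). So $D\otimes_LH_r$ has no zero divisors.
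\end{proof}

\begin{prop}[Confinement]\label{confine}
Let $Y$ be a projective variety over $L$, let $\beta\in\Br(Y)$, and let $f=(f_1,\dots,f_n)$ be a tuple of morphisms $Y\to\PP^1$. Let $Z\subset\Aff^n_k$ be a closed subvariety with $Z(k(\sigma))=Z(k)$. Suppose that for every complete valued extension $H$ of $L$ and every $\xi\in Y(H)$ with $\beta(\xi)\neq0$, the tuple $f(\xi)$ lies in $\cO_H^n$ and its residue lies on $Z$.

If $\xi,\xi'\in Y(L)$ are $R$-equivalent and $\beta(\xi)\neq0$, then $\beta(\xi')=\beta(\xi)$, and $f(\xi)$ and $f(\xi')$ have the same residue in $Z(k)$.
\end{prop}

\begin{proof}
By induction on the length of a chain, we may suppose that $\xi=\varphi(0)$ and $\xi'=\varphi(\infty)$ for a morphism $\varphi:\PP^1_L\to Y$. By (B4), $\varphi^*\beta$ is a constant class $A\in\Br(L)$. Hence $\beta(\xi')=A=\beta(\xi)\neq0$.

For $r>0$, let $\xi_r\in Y(H_r)$ be the image of the generic point of $\PP^1$. Then $\beta(\xi_r)$ is the image of $A$ in $\Br(H_r)$, which is non-zero by Lemma \ref{inject}. By the hypothesis, the $g_j:=f_j\circ\varphi$ are therefore elements of $L(s)$ with $|g_j|_r\leq1$, and the residue $z_r$ of $(g_1,\dots,g_n)$ lies on $Z$. The residue field of $H_r$ is $k$ or $k(\sigma)$, so $z_r\in Z(k)$.

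For $z\in Z(k)$, choose a lift $(a_1,\dots,a_n)\in\cO_L^n$. Then
$$
\{r>0\mid z_r=z\}=\{r>0\mid |g_j-a_j|_r<1\text{ for all }j\}
$$
is open. As $z$ varies, these sets are disjoint and cover the connected interval $(0,\infty)$. Hence one of them is the whole interval; fix the corresponding $a_j$.

It remains to note that if $g\in L(s)$ satisfies $|g|_r<1$ for all $r$, then $|g(0)|<1$ and $|g(\infty)|<1$. Indeed, $g$ has no pole at $0$, since $|g|_r$ stays bounded as $r\to0$. If $g(0)\neq0$, then $|g|_r=|g(0)|$ for small $r$. The argument at $\infty$ is the same, with $r\to\infty$. Applying this to $g_j-a_j$ gives $f_j(\xi)\equiv a_j\equiv f_j(\xi')$ for every $j$.
\end{proof}

\end{document}
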